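# A Lefschetz theorem for sections of Fano fibrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a smooth Fano variety over the function field of a curve over an algebraically closed field of any characteristic. We prove that the Drinfeld compactifications of its spaces of sections satisfy homological stability in a range linear in the height. We also prove that the compactly supported cohomology of the spaces of sections vanishes in a linear range. No assumption is made on bad fibers, accumulating subvarieties or free curves. The main tool is a local Lefschetz inequality that can be iterated without loss.

## 1. Introduction

Batyrev's heuristic predicts that the spaces of sections of a Fano fibration become simple as the height grows. Following Ellenberg and Venkatesh [EV05], one hopes to express this simplicity as homological stability in a range proportional to the height. For del Pezzo fibrations, Lehmann and Tanimoto [LT22] studied the irreducible components of these spaces by breaking sections and inducting on the height.

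Two difficulties arise when one tries to run such an induction in cohomology for an arbitrary Fano fibration. The moduli spaces can have components of much more than the expected dimension. Furthermore, their compactifications have singularities which worsen each time a section is broken. In this paper we carry out a cohomological induction that is insensitive to both problems.

Let $B$ be a smooth projective curve of genus $g$ over an algebraically closed field $k$. By a *Fano fibration* we mean a flat morphism $\pi:\mathcal X\to B$ from a projective variety whose generic fiber $\mathcal X_\eta$ is a smooth, geometrically connected Fano variety of dimension $n\ge1$. We fix:

- an embedding $\mathcal X\subset\mathbb P^N\times B$ over $B$, with $L=\mathcal O(1)$;
- a rational number $0<\epsilon\le1$ such that $-K_{\mathcal X_\eta}-\epsilon L$ is semiample on $\mathcal X_\eta$;
- a coefficient field $\Lambda=\mathbb Z/\ell$ or $\mathbb Q_\ell$, where $\ell$ is a prime invertible in $k$.

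The height of a section is its $L$-degree. We write $\operatorname{Sec}(\mathcal X/B)_d$ for the space of all sections of height $d$.

### 1.1. Main results

**Definition 1.1.** A *quasi-section* of height $d$ is a pair $(\mathcal M,x)$, taken up to isomorphism, where $\mathcal M$ is a line bundle of degree $d$ on $B$ and $x\in H^0(B,\mathcal M)^{N+1}$ is a non-zero solution of the equations of $\mathcal X$. Its *base points* are the points $b\in B$ with $x(b)=0$.

Quasi-sections of height $d$ form a projective scheme $Q_d$, the Drinfeld compactification, which contains $\operatorname{Sec}(\mathcal X/B)_d$ as an open subset. Adding a base point at a fixed $b\in B$ gives a map $Q_{d-1}\to Q_d$.

**Theorem 1.2.** *Let $\pi:\mathcal X\to B$ be a Fano fibration. There is a constant $c$ such that for all $d$ and all $b\in B$ the restriction*
$$H^i(Q_d,\Lambda)\longrightarrow H^i(Q_{d-1},\Lambda)$$
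*is an isomorphism whenever $i<\dfrac{\epsilon d-c}{n+1}-1$.*

Our second result concerns the spaces of sections themselves, and it allows us to prescribe jets. Let $D$ be an effective divisor on $B$, possibly zero, and let $s$ be a section of $\pi$ over $D$. Denote by $\operatorname{Sec}(\mathcal X/B,s)_d$ the space of sections of height $d$ extending $s$.

**Theorem 1.3.** *Let $\pi:\mathcal X\to B$ be a Fano fibration. With the same constant $c$, we have*
$$H^i_c(\operatorname{Sec}(\mathcal X/B,s)_d,\Lambda)=0\qquad\text{for }\ i<\frac{\epsilon d-c-N\deg D}{n+1}.$$

**Remark 1.4.** The sections in one numerical class form an open and closed subset, so Theorem 1.3 also holds class by class. Some positivity hypothesis is necessary. For a non-isotrivial elliptic surface of positive Mordell–Weil rank, $H^0_c(\operatorname{Sec}(\mathcal X/B)_d,\Lambda)\neq0$ for infinitely many $d$.

Both theorems come from a bound on the singularities of $Q_d$. The following statement is a global form of that bound.

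**Theorem 1.5.** *Let $\pi:\mathcal X\to B$ be a Fano fibration. For every closed subset $F\subset Q_d$ we have*
$$H^i_F(Q_d,\Lambda)=0\qquad\text{for }\ i<\frac{\epsilon d-c-\dim F}{n+1}.$$
*In particular, any two irreducible components of a connected component of $Q_d$ are joined by a chain of irreducible components in which consecutive members meet in dimension at least $\epsilon d-c-n-1$.*

For rational curves through a point we can remove the constant $c$ and compute the stable cohomology. Let $X\subset\mathbb P^N$ be a smooth Fano variety of dimension $n$ over $k$, and let $y\in X$ be represented by a vector $\hat y$. Let $Z_d(y)$ be the affine scheme of polynomial maps
$$x(t)=\hat y\,t^d+a_1t^{d-1}+\dots+a_d$$
to the affine cone over $X$. Giving $a_j$ weight $j$ makes $Z_d(y)$ a cone with vertex $o=\hat y\,t^d$. Let $P_d(y)$ be its projectivization.

**Theorem 1.6.** *Suppose that $-K_X-\epsilon L$ is nef, where $0<\epsilon\le1$. For every point $y\in X$:*

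1. *in degrees $i<\frac{\epsilon d}{n+1}-1$, the space $Z_d(y)\setminus\{o\}$ has the $\Lambda$-cohomology of a point, and $P_d(y)$ has the $\mathbb Q_\ell$-cohomology of $\mathbb P^\infty$;*
2. *the space $\operatorname{Mor}_d(\mathbb P^1,X,\infty\mapsto y)$ satisfies $H^i_c=0$ for $i<\frac{\epsilon d}{n+1}$.*

### 1.2. Geometric Manin's Conjecture

Geometric Manin's Conjecture predicts that, outside an exceptional set, a sufficiently positive algebraic class of sections is represented by one irreducible family. See [LT22, Section 10], and [Tan26, Section 3] for positive characteristic. To pass from there to Manin's Conjecture over finite fields, one needs to control the *highest* compactly supported cohomology groups of these families in a linear range.

Our results fall short of both goals. We obtain a linear range for every Fano fibration, but for the *lowest* cohomology groups. Since $Q_d$ is singular, Poincaré duality does not exchange the two ends. We therefore prove neither irreducibility nor an asymptotic formula. We also do not determine the stable groups in Theorem 1.2.

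### 1.3. Comparison to previous works

Homological stability for spaces of curves begins with Segal's theorem for projective space [Seg79]. Cohen, Jones and Segal [CJS00] proposed a general framework, and Beraldo [Ber26] proves a version of their conjecture for rationally connected complex varieties. Browning and Sawin [BS20] control the highest cohomology groups for affine hypersurfaces of low degree. Das, Lehmann, Tanimoto and Tosteson [DLTT25] use homological stability to count rational curves on quartic del Pezzo surfaces. The limit of the $Q_d$ is closely related to Gaitsgory's space of rational maps [Gai13].

The results closest to ours are the classical Lefschetz theorems. When $\mathcal X$ is a complete intersection, $Q_d$ is cut out by few equations and Theorem 1.2 follows by counting them. The idea of replacing a count of equations by a bound on local cohomology is Grothendieck's [SGA2], and we use it in the language of perverse sheaves [BBD82]. Our contributions are the following.

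- We isolate a bound on local cohomology which is preserved by extension by zero across a subset defined by $n+1$ equations (Lemma 4.3). The usual bound loses $n$ at every such step, which is too much for an induction on the height.
- We show that this bound passes from $Q_{d-1}$ to $Q_d$ (Theorem 5.1). The argument needs no description of the singularities of $Q_d$ or of the rational curves that break off.

## 2. Preliminaries

All schemes are separated and of finite type over $k$. Cohomology is étale, so we may ignore nilpotents. We omit Tate twists.

### 2.1. Local cohomology

Let $K\in D^b_c(Z,\Lambda)$ and let $z\in Z$ be a point, not necessarily closed. Let $i:T\to Z$ be the inclusion of its closure. Set
$$\delta(z)=\dim T,\qquad H^j_z(K)=\mathcal H^j(i^!K)_{\bar z},\qquad e(K,z)=\inf\{j: H^j_z(K)\neq0\}.$$
We write $D^{\ge a}$ for the standard $t$-structure and ${}^pD^{\ge a}$ for the middle perverse one. The following facts are consequences of the definitions, of base change, and of purity for smooth pairs; see [BBD82, Sections 2.2 and 4.0].

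**(E1)** If $K\in D^{\ge a}$, then $e(K,z)\ge a$ for all $z$. We have $K\in{}^pD^{\ge m}$ if and only if $e(K,z)+\delta(z)\ge m$ for all $z$. Direct image under an immersion preserves both $D^{\ge a}$ and ${}^pD^{\ge m}$.

**(E2)** The numbers $e$ and $\delta$ are unchanged by pullback along étale maps and finite universal homeomorphisms. If $f$ is finite, then $e(f_*K,z)=\inf_{f(w)=z}e(K,w)$.

**(E3)** If $C$ is a smooth curve and $w\in Z\times C$ lies over $z$, then
$$e(\mathrm{pr}^*K,w)=e(K,z)+2(\delta(z)+1-\delta(w)).$$

**(E4)** There is a finite stratification of $Z$ by smooth connected locally closed subsets $\iota_S:S\to Z$ such that each $\iota_S^!K$ has lisse cohomology sheaves. The complex $K$ is an iterated extension of the complexes
$$R\iota_{S*}\mathcal H^a(\iota_S^!K)[-a].$$
If $\eta_S$ is the generic point of $S$ and $z\in S$, then
$$e(K,z)=e(K,\eta_S)+2(\dim S-\delta(z)).$$

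### 2.2. Artin vanishing

**Lemma 2.1.** *Let $K\in{}^pD^{\ge m}(U)$.*

1. *If $j:U\to Z$ is an open immersion whose complement is locally the zero set of $r+1$ functions, then $j_!K\in{}^pD^{\ge m-r}$.*
2. *If $U$ is covered by $r+1$ affine open subsets, then $H^i_c(U,K)=0$ for $i<m-r$.*

*Proof.* For $r=0$ these are forms of Artin's vanishing theorem [BBD82, 4.1.2 and 4.1.3]. In general, use the Čech resolution of $K$ by its extensions by zero from the intersections of the $r+1$ open sets. This resolution lies in degrees $-r,\dots,0$, and the case $r=0$ applies to each term. ∎

**Corollary 2.2.** *If $Z$ is the zero set of $b$ functions on a smooth variety $A$ of dimension $a$, then $\Lambda_Z\in{}^pD^{\ge a-b}$.*

*Proof.* We may assume $b\ge1$. Apply Lemma 2.1(1) to the triangle $j_!\Lambda_{A\setminus Z}\to\Lambda_A\to\Lambda_Z$. ∎

## 3. Families of sections

### 3.1. Moduli spaces of sections

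The Fano condition enters only through the next lemma.

**Lemma 3.1.** *There is a constant $c_0$ such that for all $d$, $D$ and $s$ the constant sheaf on $\operatorname{Sec}(\mathcal X/B,s)_d$ lies in ${}^pD^{\ge m}$, where $m=\lceil\epsilon d-c_0-N\deg D\rceil$.*

*Proof.* Let $\sigma$ be a section of height $d$ and put $\Omega=\Omega_{\mathcal X/B}$. The tangent space to $\operatorname{Sec}(\mathcal X/B)$ at $\sigma$ is $\operatorname{Hom}(\sigma^*\Omega,\mathcal O_B)$. Obstructions lie in $\operatorname{Ext}^1(L\sigma^*\mathbb L_{\mathcal X/B},\mathcal O_B)$ by [Ill71, III.2.2]. Since $\mathcal X_\eta$ is smooth, the negative cohomology sheaves of $L\sigma^*\mathbb L_{\mathcal X/B}$ are torsion. Hence the obstruction space is $\operatorname{Ext}^1(\sigma^*\Omega,\mathcal O_B)$.

Let $a$ and $b$ be the dimensions of the tangent and obstruction spaces. The completed local ring at $\sigma$ is a quotient of a power series ring in $a$ variables by an ideal with at most $b$ generators. The embedding dimension and the minimal number of relations are unchanged by completion. So a neighborhood of $\sigma$ is cut out by $b$ functions in a smooth variety of dimension $a$. By Riemann–Roch,
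$$a-b=-\deg\sigma^*\Omega+n(1-g),$$
where the degree includes the length of the torsion subsheaf.

To estimate this degree, let $\rho:\mathcal X'\to\mathcal X$ be the closure of $\mathcal X_\eta$ in the Grassmannian of rank $n$ quotients of $\Omega$. There is an exact sequence
$$0\to\mathcal T\to\rho^*\Omega\to\mathcal E\to0$$
with $\mathcal E$ locally free and $\mathcal T$ zero on the generic fiber. Every section $\sigma$ lifts to a section $\sigma'$ of $\mathcal X'$. The sheaf $\mathcal T$ is killed by the ideal of a fixed divisor on $B$, and it is locally generated by a bounded number of elements. Thus $\sigma'^*\mathcal T$ has bounded length, and
$$\deg\sigma^*\Omega=\deg\sigma'^*\mathcal E+O(1).$$

A positive multiple of $-\det\mathcal E-\epsilon\rho^*L$ is globally generated on the generic fiber. After twisting by a divisor from $B$, a generating set of sections extends to $\mathcal X'$. One of these sections does not vanish identically along $\sigma'$. So the degree of $-\det\mathcal E-\epsilon\rho^*L$ on $\sigma'$ is bounded below independently of $\sigma$. This gives $a-b\ge\epsilon d-c_0$.

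Finally, the condition $\sigma|_D=s$ is locally given by $N\deg D$ further equations. We conclude by Corollary 2.2. ∎

### 3.2. Compactifications

Pairs $(\mathcal M,x)$ with $x\neq0$ are parametrized by the projectivization of a coherent sheaf on $\operatorname{Pic}^d(B)$. The equations of $\mathcal X$ cut out $Q_d$ in this scheme. For a point $b\in B$ and a linear form $\lambda$ on $\mathbb P^N$, the expression $\lambda(x(b))$ is a section of a line bundle on $Q_d$ that is ample relative to $\operatorname{Pic}^d(B)$. Hence
$$\{\lambda(x(b))\ne0\}\subset Q_d\quad\text{is affine over }\operatorname{Pic}^d(B).\tag{3.1}$$

Fix $D$ and $s$, and put $C=B\setminus D$. Let $Q_d(s)\subset Q_d$ be the locally closed set of quasi-sections that have no base point on $D$ and restrict to $s$ there. Thus $Q_d(s)=Q_d$ when $D=0$. Define
$$W_d=\{((\mathcal M,x),b): x(b)=0\}\subset Q_d(s)\times C.$$

**Lemma 3.2.**

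1. *The projection $W_d\to Q_d(s)$ is finite. The complement of its image is $\operatorname{Sec}(\mathcal X/B,s)_d$.*
2. *There is a finite universal homeomorphism $Q_{d-1}(s)\times C\to W_d$.*
3. *The set $W_d$ is locally the zero set of $n+1$ functions on $Q_d(s)\times C$.*

*Proof.* The general case follows from the case $D=0$ by restriction to $Q_d(s)$, so assume $D=0$.

A quasi-section has finitely many base points, and it is a section exactly when it has none. This proves (1). The map $((\mathcal M,x),b)\mapsto((\mathcal M(b),x),b)$ from $Q_{d-1}\times B$ to $W_d$ is proper and bijective on geometric points. This proves (2).

For (3), fix $b_0\in B$. By flatness the fiber $\mathcal X_{b_0}$ has dimension $n$. So there are linear forms $\lambda_0,\dots,\lambda_n$ with no common zero on $\mathcal X_b$ for $b$ near $b_0$. The vector $x(b)$ lies in the affine cone over $\mathcal X_b$. It therefore vanishes if and only if all the $\lambda_j(x(b))$ vanish. ∎

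The base points of a quasi-section form an effective divisor. By the argument for (2), the locus in $Q_d(s)$ where this divisor has degree at least $m$ is closed. The locus where it has degree exactly $m$ is universally homeomorphic to
$$\operatorname{Sym}^mC\times\operatorname{Sec}(\mathcal X/B,s)_{d-m}.\tag{3.2}$$

**Example 3.3.** Let $B=\mathbb P^1$ and take the constant fibration with fiber $\mathbb P^a\times\mathbb P^a$ in its Segre embedding, where $a\ge2$. Consider a map of bidegree $(d_1,d_2)$ with one base point added. It lies on exactly two components of $Q_{d_1+d_2+1}$, of bidegrees $(d_1+1,d_2)$ and $(d_1,d_2+1)$. These meet in codimension $a$. So $Q_d$ need not be a local complete intersection, even set-theoretically and even for a homogeneous fiber.

## 4. A Lefschetz lemma

The following condition interpolates between the standard and the perverse $t$-structures. The integer $n$ is fixed throughout.

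**Definition 4.1.** Let $v$ be a real number. A complex $K$ on $Z$ has *level at least $v$* if for every $z\in Z$
$$(n+1)\,e(K,z)+\delta(z)\ge v.\tag{4.1}$$
We say that $Z$ has level at least $v$ if $\Lambda_Z$ does.

This condition is stable under extensions of complexes.

**Lemma 4.2.**

1. *If $\Lambda_Z\in{}^pD^{\ge m}$, then $Z$ has level at least $m$.*
2. *If $Z$ has level at least $v$ and $C$ is a smooth curve, then $Z\times C$ has level at least $v+1$.*
3. *A complex of level at least $v$ is an iterated extension of complexes $P$ for which there are integers $a,t$ with*
$$P\in D^{\ge a}\cap{}^pD^{\ge a+t},\qquad (n+1)a+t\ge v.\tag{4.2}$$

*Proof.* Part (1) follows from (E1), because $e(\Lambda_Z,z)\ge0$. Part (2) follows from (E3): either $\delta$ increases by $1$ and $e$ is unchanged, or $\delta$ is unchanged and $e$ increases by $2$.

For (3), take the non-zero complexes $P=R\iota_{S*}\mathcal H^a(\iota_S^!K)[-a]$ of (E4), with $t=\dim S$. The first condition in (4.2) holds by (E1). The second holds because $a\ge e(K,\eta_S)$. ∎

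The next lemma is the key estimate. Extension by zero loses $n$ in the perverse $t$-structure, but along the boundary it gains $1$ in the standard one. In (4.1) these two effects cancel.

**Lemma 4.3.** *Let $j:U\to Z$ be an open immersion whose complement $H$ is locally the zero set of $n+1$ functions. If $K$ has level at least $v$ on $U$, then $j_!K$ has level at least $v$ on $Z$.*

*Proof.* We only need to check (4.1) at points $z\in H$. By Lemma 4.2(3) it is enough to do this for $j_!P$, where $P$ satisfies (4.2). Put $e=e(j_!P,z)$, and let $i:H\to Z$ be the inclusion.

The complex $i^!j_!P$ lies in $D^{\ge a}$. Its cohomology sheaf in degree $a$ is the sheaf of sections of $j_!\mathcal H^a(P)$ supported on $H$, which is zero. Hence
$$e\ge a+1.$$
On the other hand, Lemma 2.1(1) gives
$$e+\delta(z)\ge a+t-n.$$
Adding $n$ times the first inequality to the second, we obtain
$$(n+1)e+\delta(z)\ge(n+1)a+t\ge v.\qquad∎$$

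We will also need a global version.

**Lemma 4.4.** *Suppose that $U$ has level at least $v$ and is covered by $r+1$ affine open subsets. Then $H^i_c(U,\Lambda)=0$ whenever $(n+1)i<v-r$.*

*Proof.* Let $P$ satisfy (4.2), and suppose that $H^i_c(U,P)\ne0$. Then $i\ge a$. By Lemma 2.1(2) we also have $i\ge a+t-r$. Adding $n$ times the first inequality to the second gives $(n+1)i\ge v-r$. Now apply Lemma 4.2(3). ∎

## 5. Breaking quasi-sections

We now carry out the induction on the height. It uses only the properties listed in Lemma 3.2, so we state it abstractly.

**Theorem 5.1.** *Let $C$ be a smooth curve, let $Z$ and $Z^-$ be schemes, and let $W\subset Z\times C$ be a closed subset that is finite over $Z$. Assume that:*

1. *$W$ is locally the zero set of $n+1$ functions;*
2. *there is a finite universal homeomorphism $Z^-\times C\to W$;*
3. *$Z^-$ has level at least $v-1$;*
4. *the complement of the image of $W$ in $Z$ has level at least $v$.*

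*Then $Z$ has level at least $v$.*

The idea is to apply Lemma 4.3 to the locus where a base point appears. The position of that base point is allowed to depend on the quasi-section.

*Proof.* Call a point of $Z$ *bad* if (4.1) fails there for $\Lambda_Z$. Suppose that there is a bad point, and choose one, $z$, with $\delta(z)$ maximal.

**Step 1: we may assume that every bad point lies in the closure of $z$.**

Choose a stratification for $\Lambda_Z$ as in (E4). By the formula for $e$ given there, a stratum that contains a bad point has a bad generic point. If such a generic point $\eta_S$ specializes to $z$, then $\eta_S=z$ by maximality. We delete from $Z$ the closures of all the bad generic points $\eta_S\neq z$. This leaves an open neighborhood of $z$ with the required property.

By (2), (3), Lemma 4.2(2) and (E2), the scheme $W$ has level at least $v$. From now on we use (2) and (3) only through this fact. It is preserved when we shrink $Z$.

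**Step 2: we may assume that there is a morphism $\beta:Z\to C$ whose graph meets $W$ over $z$.**

By (4) there is a point $w\in W$ over $z$. The extension $k(w)/k(z)$ is finite. Passing to an étale neighborhood of $z$, we can realize its separable part. In characteristic $p$ we can then realize its inseparable part by pulling back along a power of Frobenius, which is a finite universal homeomorphism.

After these changes, $w$ gives a map $\operatorname{Spec}k(z)\to C$. Since $C$ is smooth, this map lifts to the henselization of $\mathcal O_{Z,z}$. It therefore extends to a morphism $\beta$ on a further étale neighborhood.

By (E2), these base changes preserve the badness of $z$, the conclusion of Step 1 and the level of $W$. They also preserve (1) and the finiteness of $W\to Z$.

**Step 3: the contradiction.**

Let $H\subset Z$ be the preimage of $W$ under the graph of $\beta$, with its reduced structure. Let $j:U\to Z$ be the complement. The set $H$ is closed and contains $z$, so it contains every bad point by Step 1. Thus $U$ has level at least $v$. By (1) and Lemma 4.3, so does $j_!\Lambda_U$.

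Let $m$ be any integer with $(n+1)m+\delta(z)<v$. Then $H^m_z(j_!\Lambda_U)=0$. The triangle $j_!\Lambda_U\to\Lambda_Z\to\Lambda_H$ shows that the map
$$H^m_z(\Lambda_Z)\longrightarrow H^m_z(\Lambda_H)\tag{5.1}$$
is injective.

The graph of $\beta$ factors the inclusion of $H$ as $H\to W\xrightarrow{\ \mu\ }Z$. Hence (5.1) factors through $H^m_z(\mu_*\Lambda_W)$. This group vanishes by (E2), because $\mu$ is finite and $W$ has level at least $v$.

So (5.1) is both injective and zero. Thus $H^m_z(\Lambda_Z)=0$ for all such $m$, which contradicts the badness of $z$. ∎

**Corollary 5.2.** *Let $\pi:\mathcal X\to B$ be a Fano fibration. For all $d$, $D$ and $s$, the space $Q_d(s)$ has level at least*
$$v(d):=\epsilon d-c_0-N\deg D.$$

*Proof.* We induct on $d$, starting from the empty spaces with $d<0$. Apply Theorem 5.1 with $Z=Q_d(s)$, $Z^-=Q_{d-1}(s)$ and $W=W_d$. Conditions (1) and (2) are given by Lemma 3.2. Condition (3) holds by induction, since $v(d-1)=v(d)-\epsilon\ge v(d)-1$. Condition (4) follows from Lemma 3.1 and Lemma 4.2(1). ∎

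## 6. Homological stability

Set
$$r=(n+1)(g+1)-1,\qquad c=c_0+r,\qquad w(d)=\frac{v(d)-r}{n+1}.$$
We define a space $U_d$ and an affine curve $C^\circ$ as follows.

- If $D\ne0$, let $U_d=Q_d(s)$ and $C^\circ=B\setminus D$.
- If $D=0$, fix $b\in B$. Let $U_d\subset Q_d$ be the open set where $b$ is not a base point, and let $C^\circ=B\setminus\{b\}$.

**Proposition 6.1.** *We have $H^i_c(U_d,\Lambda)=0$ for $i<w(d)$.*

*Proof.* By Corollary 5.2 and Lemma 4.4, it suffices to cover $U_d$ by $r+1$ affine open subsets. The projective variety $\operatorname{Pic}^d(B)$ is covered by $g+1$ affine open subsets.

If $D=0$, choose linear forms $\lambda_0,\dots,\lambda_n$ with no common zero on $\mathcal X_b$. Then $U_d$ is the union of the $n+1$ sets $\{\lambda_j(x(b))\neq0\}$. Each is affine over $\operatorname{Pic}^d(B)$ by (3.1).

If $D\neq0$, choose for each $b\in D$ a linear form $\lambda_b$ that does not vanish at $s(b)$. Then $U_d$ is closed in the intersection of the sets $\{\lambda_b(x(b))\neq0\}$. So $U_d$ is itself affine over $\operatorname{Pic}^d(B)$. ∎

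*Proof of Theorem 1.2.* Take $D=0$. The complement of $U_d$ in $Q_d$ is universally homeomorphic to $Q_{d-1}$. The result follows from Proposition 6.1 and the exact sequence
$$H^i_c(U_d,\Lambda)\to H^i(Q_d,\Lambda)\to H^i(Q_{d-1},\Lambda)\to H^{i+1}_c(U_d,\Lambda).\qquad∎$$

*Proof of Theorem 1.3.* Write $M_d=\operatorname{Sec}(\mathcal X/B,s)_d$. We show by induction on $d$ that $H^i_c(M_d,\Lambda)=0$ for $i<w(d)$.

By (3.2), the closed subset $Y=U_d\setminus M_d$ has strata universally homeomorphic to $\operatorname{Sym}^mC^\circ\times M_{d-m}$ with $m\ge1$. The variety $\operatorname{Sym}^mC^\circ$ is smooth and affine of dimension $m$, so it has no compactly supported cohomology below degree $m$. By induction and the Künneth formula, the $m$-th stratum has none below degree
$$m+w(d-m)\ge w(d).$$
Hence $H^i_c(Y,\Lambda)=0$ for $i<w(d)$. We conclude by Proposition 6.1 and the exact sequence
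$$H^{i-1}_c(Y,\Lambda)\to H^i_c(M_d,\Lambda)\to H^i_c(U_d,\Lambda).\qquad∎$$

*Proof of Theorem 1.5.* Let $\iota:F\to Q_d$ be the inclusion. For $z\in F$, Corollary 5.2 gives
$$e(\iota^!\Lambda,z)=e(\Lambda,z)\ge\frac{\epsilon d-c-\dim F}{n+1}.$$
By (E4) and (E1), the complex $\iota^!\Lambda$ has no cohomology sheaves below this bound. This proves the vanishing.

If $\dim F<\epsilon d-c-n-1$, then $H^0_F=H^1_F=0$. So removing $F$ does not change the set of connected components of $Q_d$. Take $F$ to be the union of all intersections of two distinct irreducible components that have dimension less than $\epsilon d-c-n-1$. This gives the last assertion. ∎

## 7. Rational curves through a point

*Proof of Theorem 1.6.* Consider the constant fibration $X\times\mathbb P^1\to\mathbb P^1$ with $D=\infty$ and $s=y$. Normalizing the leading coefficient identifies $Q_d(s)$ with $Z_d(y)$.

At a map $f\in\operatorname{Mor}_d(\mathbb P^1,X,\infty\mapsto y)$, the tangent and obstruction spaces are $H^0(f^*T_X(-1))$ and $H^1(f^*T_X(-1))$. Their dimensions differ by
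$$-K_X\cdot f_*\mathbb P^1\ge\epsilon d.$$
Using this estimate in place of Lemma 3.1, the proof of Corollary 5.2 shows that $Z_d(y)$ has level at least $\epsilon d$.

Since $Z_d(y)$ is affine, Lemma 4.4 applies with $r=0$. The proof of Theorem 1.3, with $w(d)=\epsilon d/(n+1)$, now gives (2).

For (1), apply (4.1) at the vertex $o$, where $\delta(o)=0$. We obtain
$$H^i_{\{o\}}(Z_d(y),\Lambda)=0\qquad\text{for }\ i<\frac{\epsilon d}{n+1}.$$
The $\mathbb G_m$-action extends to a homotopy $\mathbb A^1\times Z_d(y)\to Z_d(y)$ from the identity to the constant map with value $o$. So $Z_d(y)$ has the cohomology of a point. By the exact sequence of cohomology with supports, the same holds for $Z_d(y)\setminus\{o\}$ in degrees $i<\frac{\epsilon d}{n+1}-1$.

The action on $Z_d(y)\setminus\{o\}$ has finite stabilizers. Hence $P_d(y)$ has the same $\mathbb Q_\ell$-cohomology as the quotient stack $[(Z_d(y)\setminus\{o\})/\mathbb G_m]$. The Leray spectral sequence for the map from this stack to $B\mathbb G_m$ identifies its cohomology with
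$$H^*(B\mathbb G_m,\mathbb Q_\ell)=H^*(\mathbb P^\infty,\mathbb Q_\ell)$$
in the stated range. ∎
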